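# Polynomial Diffeomorphisms of $\mathbf C^2$: Critical Points and the Monodromy of Horseshoes

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

The subject of this paper is the parameter space of the complex Hénon family
$$f(x,y)=(y,\;y^2+c-ax),\qquad a\ne0 .$$
Let $K$ be the set of points whose orbits are bounded in both directions of time. When $|c|$ is large compared with $(1+|a|)^2$, the set $K$ is hyperbolic and $f|_K$ is conjugate to the shift $\sigma$ on $\Sigma=\{0,1\}^{\mathbf Z}$. The parameters with $K$ hyperbolic form an open set, and its component containing this region is the *horseshoe locus* $\mathcal H$. Following the points of $K$ around a loop in $\mathcal H$ gives a homeomorphism of $\Sigma$ which commutes with $\sigma$. These *monodromies* form a subgroup $\Gamma$ of $\mathrm{Aut}(\sigma)$.

In one variable the corresponding group is known. Blanchard, Devaney and Keen [BDK] showed that every automorphism of the one-sided $d$-shift comes from a loop of polynomials whose critical points all escape. A quadratic polynomial has only one critical value to move. The complement of the Mandelbrot set $M$ is an annulus, and the group has order two.

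Bedford and Smillie [BS5] found that for a Hénon map the critical point is replaced by an infinite set, the critical points of the Green function $G^+$ on unstable manifolds. For horseshoes they described how this set is organized in generations. The group $\mathrm{Aut}(\sigma)$ is correspondingly large: it contains every finite group and is not finitely generated. It is the direct product of $\langle\sigma\rangle$ and the subgroup of *inert* automorphisms (see §1). Hubbard conjectured that $\Gamma$ and $\sigma$ generate $\mathrm{Aut}(\sigma)$; see [BS].

The strongest earlier result known to us is that of Arai [A]. He proved, with computer assistance, that $\Gamma$ contains several explicit involutions and an element of infinite order. Lipa [L], following experiments of Koch, described conjecturally how parts of $M$ split into "herds" when $a\ne0$, and which automorphisms should result from passing between them. The underlying one-dimensional combinatorics is studied in [IR].

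Our main result (Theorem 5.3) is that Hubbard's conjecture holds on periodic points.

**Theorem.** *Let $h$ be an inert automorphism of the shift. For every $n$ there is a loop in $\mathcal H$ whose monodromy agrees with $h$ at all periodic points of period at most $n$.*

It follows (Corollary 5.4) that finitely many saddle orbits can be permuted in any way that respects their periods, without leaving the horseshoe locus. It also follows that neither $\Gamma$ nor $\pi_1(\mathcal H)$ is finitely generated.

Our second result (Theorem 2.2) realizes $h$ on all of $\Sigma$. Here we pass to an iterate $f^k$ and let its $k$ factors vary independently, which gives a horseshoe locus $\mathcal H_k$.

**Theorem.** *An automorphism of the shift is the monodromy of a loop in some $\mathcal H_k$ if and only if it is inert.*

We do not prove the conjecture itself: in the first theorem the loop depends on $n$, and in the second it leaves the quadratic family. The first theorem uses one of Arai's loops, for period three only. Nothing else in the paper depends on a computer.

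The loops in the first theorem come from the first generation of the critical set. For small $a$ the critical values form two clusters, near $c\pm a\sqrt{-c}$, and the two parameters move these clusters independently. While one cluster escapes, it opens gaps in the Julia set, and the other can be led through one of the gaps. We then exchange their roles. In this way a path of horseshoes passes from one side of the Mandelbrot set to the other.

In §1 we define monodromy in a form that allows degenerate parameters, and we use $G^+$ to show that it is inert. The second theorem is proved in §2. In §3 we construct the passages through $M$. In §4 we assemble them into loops which exchange two orbits, and in §5 we determine the group generated by these exchanges.

## §1. Horseshoes and Their Monodromy

We regard orbits as solutions of the recurrence
$$e_ny_{n+1}+a_ny_{n-1}=y_n^2+c_n,\qquad n\in\mathbf Z,\tag{1.1}$$
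whose coefficients $\lambda=(e,a,c)\in\mathbf C^{3k}$ have period $k$ and are allowed to vanish. Let $K_\lambda$ be the set of bounded solutions. Their sup norms satisfy $\|y\|^2\le(\|e\|+\|a\|)\|y\|+\|c\|$. Thus $K_\lambda$ is compact in the product topology and depends upper semicontinuously on $\lambda$. We put
$$(L_yv)_n=e_nv_{n+1}+a_nv_{n-1}-2y_nv_n .$$
We call $\lambda$ *regular* if, for every $y\in K_\lambda$, neither $L_y$ nor its transpose annihilates a nonzero bounded sequence.

**Lemma 1.1.** *The set of regular parameters is open. Over it the operators $L_y$ are invertible on $\ell^\infty$, and the sets $K_\lambda$ move continuously, by homeomorphisms commuting with $\sigma^k$.*

**Proof.** Let $\lambda$ be regular. We claim that there is $\eta>0$ with $\|L_yv\|\ge\eta\|v\|$ for all $\lambda'$ near $\lambda$ and all $y\in K_{\lambda'}$. Otherwise take a sequence of counterexamples with $\|v\|=1$, and shift each by a multiple of $k$ so that $|v_j|\ge1/2$ for some $0\le j<k$. A pointwise limit contradicts the regularity of $\lambda$. The same argument applies to the transpose, so the regular set is open.

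The operator $L_y$ has closed range and is the adjoint of an injective operator on $\ell^1$. Hence it is onto, and $\|L_y^{-1}\|\le1/\eta$. If $y\in K_\lambda$, then $y+v\in K_{\lambda'}$ exactly when $L_yv$ equals $v^2$ plus an affine term of size $O(|\lambda'-\lambda|)$. The contraction principle gives a unique solution with $\|v\|\le\eta/4$, and it is $O(|\lambda'-\lambda|)$. Exchanging $\lambda$ and $\lambda'$ shows that $y\mapsto y+v$ is a bijection. By uniqueness it commutes with $\sigma^k$ and has closed graph, so it is a homeomorphism. $\square$

When all $e_n=1$ and $a_n\ne0$, equation (1.1) describes the orbits of $f=f_k\circ\cdots\circ f_1$, where $f_n(x,y)=(y,y^2+c_n-a_nx)$. By Mather's criterion, regularity is then equivalent to hyperbolicity of $K$. We take as base point $a_n=1$, $c_n=-R^2$, with $R$ large, and we let $\mathcal H_k$ be its component in the set of regular compositions. Thus $\mathcal H_1=\mathcal H$.

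Dividing $y$ by $R$ turns the base point into $(e,a,c)=(1/R,1/R,-1)$. This is close to the regular parameter $(0,0,-1)$, whose solutions are all sequences of signs. We identify $K$ with $\Sigma$ by writing $1$ for the negative sign and $0$ for the positive one.

Two points of $\Sigma$ lie in the same unstable set if they agree far enough to the left. The unstable sets carry natural measures, which give mass $2^{-n}$ to $\{x':x'_j=x_j\text{ for }j\le n\}$. An automorphism of $\sigma^k$ multiplies these measures by an integer power of $2$; this is its dimension representation [BLR]. It is *inert* if the factor is $1$. Every automorphism is therefore a power of $\sigma$ times an inert one.

**Lemma 1.2.** *The monodromy of a loop in $\mathcal H_k$ is inert.*

**Proof.** Let $G^+=\lim2^{-kn}\log^+|f^n|$, and consider the measures $\frac1{2\pi}dd^cG^+$ on unstable manifolds, as in [BS5]. At the base point, the points with prescribed symbols for $j\le0$ lie on an unstable graph over the disk $|y|<2R$, and this graph has mass $1$. Since $G^+\circ f=2^kG^+$, these measures are the natural ones.

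For any parameter in $\mathcal H_k$, a compact open subset of an unstable set is enclosed by a cycle $\gamma$ which lies in the unstable manifold and in $\{G^+>0\}$. Its mass is $\frac1{2\pi}\int_\gamma d^cG^+$. For large $n$ we have $2^{kn}G^+=\log|\varphi^+\circ f^n|$ near $\gamma$, where $\varphi^+$ is the Böttcher function. So the mass lies in $\mathbf Z[1/2]$. It varies continuously with the parameter, and is therefore constant along paths. $\square$

For $k=1$ we write $\lambda=(c,a)$, with $e=1$, and we record three facts for later use.

First, a loop of regular parameters may be pushed off the line $a=0$. So we may use this line in constructing elements of $\Gamma$.

Second, if $a=0$ and $c\notin M$, then $y^2+c$ is expanding on its Julia set, so $(c,0)$ is regular. The segment from the base point to $(-R^2,0)$ is regular as well. On the simply connected set $\mathbf C-(M\cup\mathbf R_+)$ our coding is the usual one. If $c$ has external angle $\theta$, the rays of angles $\theta/2$ and $(\theta+1)/2$ divide the plane, and the side containing $c$ has symbol $1$. A large circle in the $c$-plane exchanges the two symbols. Thus *complementation belongs to $\Gamma$*.

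Third, $(y_n)\mapsto(y_{-n}/a)$ carries solutions for $(c,a)$ to solutions for $(c/a^2,1/a)$. This involution of the parameters preserves hyperbolicity and fixes the base point. Thus *$\Gamma$ is invariant under conjugation by the reversal $(x_n)\mapsto(x_{-n})$*.

## §2. Compositions and Block Permutations

A *block permutation* of length $k$ cuts $\mathbf Z$ into intervals of length $k$ and applies one fixed permutation of $\{0,1\}^k$ to each of them. We realize these maps by using degenerate parameters, in the spirit of the anti-integrable limit [AA].

**Lemma 2.1.** *Every block permutation of length $k$ is the monodromy of a loop in $\mathcal H_k$.*

**Proof.** After renumbering, one block is $\{1,\dots,k\}$. If $a_1=e_k=0$, then (1.1) splits into identical systems of $k$ equations, one for each block. Such a parameter is regular when all solutions of the finite system are nondegenerate. These parameters form a Zariski open, hence connected, subset of a vector space, and it contains $(0,0,-1)$. Its loops act on every block through the same group $P$ of permutations of $\{0,1\}^k$. We show that $P$ is the full symmetric group.

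Turning $c_j$ around $0$ changes the $j$th symbol. Next let one coefficient $e_j$ be nonzero, so that $y_j^2=\pm e_j-c_j$ according to the sign of $y_{j+1}$. We may turn either of these two numbers around $0$ while the other stays fixed. This adds the $(j+1)$st symbol to the $j$th, modulo $2$. Using $a_j$ instead, we add the $(j-1)$st symbol to the $j$th. These operations generate the affine group of $(\mathbf Z/2)^k$, so $P$ is doubly transitive.

Now take all $a_j=0$, and $e_j=1$ for $j<k$. The system is $y_{j+1}=y_j^2+c_j$ for $j<k$, together with $y_k^2+c_k=0$. For generic $c_2,\dots,c_k$ the variable $y_2$ takes $2^{k-1}$ distinct values. Turning $c_1$ around one of them exchanges exactly two solutions. A doubly transitive group containing a transposition is the symmetric group.

It remains to move a loop into $\mathcal H_k$. We base it at $(1/R,1/R,-1)$ and perturb it, by Lemma 1.1, so that no $e_n$ or $a_n$ vanishes. Appending loops $e_n=e^{i\theta}/R$, which have trivial monodromy, we arrange that each $e_n$ has winding number zero. The linear equations $\log s_{n+1}-2\log s_n=\log e_n$ have a unique $k$-periodic solution. It is single valued along the loop, and $s_n=R$ at the base point. In the variables $s_ny_n$, equation (1.1) has $e_n=1$, and we have the required loop. $\square$

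**Theorem 2.2.** *An automorphism of $\sigma$, or of a power of $\sigma$, is the monodromy of a loop in some $\mathcal H_k$ if and only if it is inert.*

**Proof.** Necessity is Lemma 1.2. By a theorem of Kari [K], which is closely related to one of Wagoner [W], an inert automorphism of a full shift is the product of two block permutations of the same length. Now apply Lemma 2.1. $\square$

## §3. Passing Through the Mandelbrot Set

From here on $k=1$. In this section we join two parameter rays which land at the same point of $M$ by a path of regular parameters (Theorem 3.5).

Let $p(y)=y^2+c_0$ and $z_n=p^n(0)$. Suppose that $z_l=\alpha$, with $l$ minimal, where $\alpha$ is a fixed point at which $q\ge2$ external rays land. Its multiplier $\kappa=2\alpha$ satisfies $|\kappa|>1$. We write $Z=\{z_1,\dots,z_l\}$. The Julia set $J$ is a dendrite, and the Hubbard tree $T$ is the smallest connected subset of $J$ containing $Z$ and $0$. We use the following standard facts [DH]:

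- $p(T)\subset T$, and $c_0$ is an endpoint of $T$.
- $T$ has $q$ branches at $\alpha$. They alternate with the $q$ rays and are permuted cyclically.
- Every arc in $J$ has a forward image containing $0$.

Let $\pm s$ be the two preimages of $0$. We say that $c_0$ is *passable* if both belong to $T$.

Put $\lambda_0=(c_0,0)$ and $\epsilon=|\kappa|^{-N}$. We consider parameters with
$$|\lambda-\lambda_0|\le B\epsilon,\tag{3.1}$$
where $B$ is fixed and $N\to\infty$. Constants may depend on $B$, but not on $N$. By upper semicontinuity, all terms of all bounded solutions lie within $o(1)$ of $J$.

**Lemma 3.1.** *Suppose that $N$ is large, that (3.1) holds, and that $|y_0|\ge\epsilon^{7/8}$ for every $y\in K_\lambda$. Then $\lambda$ is regular.*

**Proof.** We construct an expanding metric. The letter $\nu$ denotes a constant greater than $1$, independent of $N$, which may decrease from line to line. The orbifold metric of $p$ has a density $\omega$ near $J$ which equals $\prod_j|z-z_j|^{-1/2}$ times a positive continuous function, and which satisfies
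$$|2z|\,\omega(p(z))\ge\nu\,\omega(z).\tag{3.2}$$
Choose weights $w_1,\dots,w_l>0$ with $w_{j+1}\min(|2z_j|,|2z_j|^{1/20})\ge2w_j$ for $j<l$, and set $w_{l+1}=w_l$. Put
$$\omega_1(z)=\omega(z)+\eta\sum_{j=1}^lw_j|z-z_j|^{-19/20}.$$
In a small disk $D_j$ about $z_j$ we have
$$|2z|\,w_{j+1}|p(z)-z_{j+1}|^{-19/20}\ge\nu\,w_j|z-z_j|^{-19/20}.$$
For $j=l$ this holds because $|\kappa|>1$. Outside $D_j$, the $j$th added term is $O(\eta)\,\omega$. So $\omega_1$ satisfies (3.2) if $\eta>0$ is fixed and small.

Let $\omega_2=\min(\omega_1,w_j\epsilon^{-9/10})$ in $D_j$, and $\omega_2=\omega_1$ elsewhere. We claim that $\omega_2$ satisfies (3.2) for $|z|\ge\epsilon^{7/8}$. This is clear unless the truncation is active at $p(z)$, and in that case $z$ is within $o(1)$ of a point of $p^{-1}(Z)$. If this point is in $Z$, the claim follows from the choice of weights. If it is not, then $\omega_2(z)$ is bounded, while the left side is at least a constant times $\epsilon^{7/8-9/10}$, which tends to infinity.

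The function $\omega_2$ is constant on disks about the $z_j$ of radius comparable to $\epsilon^{18/19}$, which is much larger than $\epsilon$. Hence a displacement of size $O(\epsilon)$ changes $\omega_2$ by a factor $1+o(1)$. For $y\in K_\lambda$ we have $y_{n+1}=p(y_n)+O(\epsilon)$. So the numbers $r_n=\omega_2(y_n)$ satisfy
$$|2y_n|\,r_{n+1}\ge\nu r_n,\qquad |a|\,\frac{\sup r_n}{\inf r_n}=O(\epsilon^{1/10}).$$
If $L_yv=0$, then $2y_nv_n=v_{n+1}+av_{n-1}$, and therefore
$$\sup r_n|v_n|\le\nu^{-1}(1+o(1))\sup r_n|v_n| .$$
A bounded $v$ must vanish. The transposed equation $2y_nv_n=v_{n-1}+av_{n+1}$ gives the same inequality for $\sup|v_n|/r_{n+1}$. $\square$

Our task is thus to make every orbit which comes within $\epsilon^{7/8}$ of the critical point escape. We first choose coordinates on the parameter space.

The operator $(v_n)\mapsto(v_{n+1}-2z_nv_n)$ is invertible on bounded sequences indexed by $n\ge1$. By the implicit function theorem there are $z_n(\lambda)=z_n+O(|\lambda-\lambda_0|)$, uniformly in $n$ and holomorphic in $\lambda$, which solve (1.1) for $n\ge1$ with $z_0(\lambda)=0$. Put
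$$v_\pm(\lambda)=c\mp as-z_1(\lambda).$$
We have $\partial v_\pm/\partial c\ne0$ at $\lambda_0$, by the transversality theorem of Douady and Hubbard for Misiurewicz points (see [DH], [T]). Also $v_+-v_-=-2as$. So $(v_+,v_-)$ are local coordinates. We define $\lambda_N(t_+,t_-)$ by
$$v_+=\kappa^{-N}t_+,\qquad v_-=\kappa^{-N}t_- .$$
For bounded $t_\pm$ this parameter satisfies (3.1), and it has $a=0$ when $t_+=t_-$.

The functions $v_\pm$ locate the two clusters of critical values. Indeed, if $y\in K_\lambda$ and $y_n$ is small, then $y_{n-1}=\pm s+O(|y_n|+\epsilon)$ for one choice of sign. With that sign,
$$y_{n+1}-z_1(\lambda)=y_n^2+v_\pm+O(\epsilon|y_n|+\epsilon^2).\tag{3.3}$$

The subsequent orbit is governed by the Poincaré function
$$\psi(t)=\lim_{i\to\infty}p^{\,l-1+i}(c_0+\kappa^{-i}t).$$
The convergence is locally uniform, with error $O(|\kappa|^{-i})$. We have $\psi(0)=\alpha$, $\psi'(0)\ne0$ and $\psi(\kappa t)=p(\psi(t))$. Let $E=\psi^{-1}(\mathbf C-J)$.

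**Lemma 3.2.** *Let $y\in K_\lambda$ with $|y_0|$ sufficiently small. Suppose that $y_1-z_1(\lambda)=\kappa^{-i}t$, where $t=O(1)$ and $0\le i\le N+O(1)$. Then*
$$y_{l+i}=\psi(t)+O(N\epsilon+|\kappa|^{-i}+|y_0|).$$

**Proof.** The differences $d_n=y_n-z_n(\lambda)$ satisfy $d_0=y_0$ and
$$d_{n+1}=(2z_n(\lambda)+d_n)d_n-ad_{n-1},\qquad n\ge1.$$
We compare them with $d'_n=p^{n-1}(c_0+\kappa^{-i}t)-z_n$, which is $O(|\kappa|^{n-i})$ for $1\le n\le l+i$. Let $\Delta_n=|\kappa|^{i-n}|d_n-d'_n|$. Then $\Delta_1=0$, and $\Delta_2=O(\epsilon+|y_0|)$ because $a\kappa^i$ is bounded. As long as the earlier $\Delta_j$ are at most $1$, we have for $2\le n<l+i$
$$\Delta_{n+1}\le\big(|2z_n/\kappa|+C|\kappa|^{n-i}\big)\Delta_n+C\epsilon .$$
Since $2z_n=\kappa$ for $n\ge l$, products of consecutive factors in parentheses are uniformly bounded. By induction $\Delta_n=O(N\epsilon+|y_0|)\le1$ up to $n=l+i$. $\square$

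**Corollary 3.3.** *For each compact $Q\subset E$ there are $i_0$ and $\delta>0$ such that, for large $N$, no $y\in K_\lambda$ satisfies both $|y_n|\le\delta$ and $y_{n+1}-z_1(\lambda)\in\kappa^{-i}Q$ with $i_0\le i\le N$.*

**Proof.** Otherwise $y_{n+l+i}$ would be close to $\psi(Q)$, which is at positive distance from $J$. $\square$

Next we describe the set $E$. Lift the branches of $T$ and the rays at $\alpha$ by the local inverse of $\psi$, and extend the lifts by multiplication by $\kappa$. We obtain $q$ *arms* and $q$ *lifted rays*. These are simple arcs from $0$ to $\infty$, invariant under $\kappa^q$ and disjoint except at $0$. The arms divide the plane into $q$ sectors, each containing one lifted ray. The arms are disjoint from $E$, and the lifted rays, with $0$ removed, lie in $E$.

**Lemma 3.4.** *The part of $E$ in each sector is connected. If $c_0$ is passable, then for each arm and each sign there are a point $t^*$ on the arm and $j\ge0$ with $\psi(\kappa^jt^*)=\pm s$. The function $\phi(t)=\psi(\kappa^{j+1}t)$ is a local coordinate at $t^*$, in which the arm is symmetric under $\phi\mapsto-\phi$.*

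**Proof.** If $t\in E$, the points $\psi(\kappa^{-qn}t)$ tend to $\alpha$ outside $J$. Since $J$ is locally connected, for large $n$ such a point can be joined to one of the $q$ rays by an arc of small diameter in $\mathbf C-J$. Lifting this arc and multiplying by $\kappa^{qn}$, we join $t$ to a lifted ray within $E$. This proves the first statement.

The image of the arms under $\psi$ is a connected, forward invariant subset of $T$ which contains an arc. It therefore contains $0$ and $Z$, and equals $T$. So $\psi$ takes both values $\pm s$ on the arms. Division by powers of $\kappa$ gives a point $t^*$ on each arm.

An orbit of $p$ meets $0$ at most once, so $\phi'(t^*)\ne0$. Near $t^*$, the map $\phi$ takes the arm to an arc of $T$ through $0$. Since $c_0$ is an endpoint of $T$, this arc is locally the full preimage of the branch of $T$ at $c_0$, and so it is symmetric. $\square$

**Theorem 3.5.** *Let $c_0$ be passable. Any two parameter rays landing at $c_0$ can be joined by a path of regular parameters in an arbitrarily small neighborhood of $(c_0,0)$.*

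**Proof.** Throughout, $N$ is a large multiple of $q$. By (3.3), a bounded solution with $|y_0|<\epsilon^{7/8}$ satisfies
$$y_1-z_1(\lambda)=\kappa^{-N}\big(t_\pm+O(\epsilon^{3/4})\big)\tag{3.4}$$
for one of the two signs. By Corollary 3.3, a sign cannot occur if the corresponding $t_\pm$ lies in a fixed compact subset of $E$. So by Lemma 3.1 we may move $t_+$ and $t_-$ along any fixed paths in $E$, and $\lambda_N(t_+,t_-)$ remains regular.

We now fix $t_-\ne0$ on a lifted ray $\gamma$, and show that $t_+$ can cross any arm. Choose $t^*$, $j$ and $\phi$ for this arm as in Lemma 3.4, with $\psi(\kappa^jt^*)=-s$. Let $I$ be the arc of $\gamma$ from $\kappa^{-q}t_-$ to $t_-$, and let $Q\subset E$ be a compact neighborhood of $I$. Fix a large multiple $i_0$ of $q$, independent of $N$, and put $w_0=\kappa^{-i_0}t_-$. Define a path of values $t_+$ near $t^*$ by
$$\phi(t_+)^2=w-\kappa^{-N}t_-,\tag{3.5}$$
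where $w$ runs along $\gamma$ from $w_0$ down to $\kappa^{-N}t_-$ with one choice of square root, and then back to $w_0$ with the other.

We claim that these parameters are regular. Suppose that a bounded solution has $|y_0|<\epsilon^{7/8}$. The sign in (3.4) must be $+$. Put $n=l+N+j+1$. By Lemma 3.2, $y_{n-1}$ is close to $-s$, and
$$y_n=\phi(t_+)+O(\epsilon^{3/4}).$$
Thus the orbit has returned near the critical point, this time with the other sign. We have $\epsilon=O(|w|)$ and $\phi(t_+)=O(|w|^{1/2})$. So (3.3) and (3.5) give
$$y_{n+1}-z_1(\lambda)=\phi(t_+)^2+\kappa^{-N}t_-+O(\epsilon^{3/4}|w|^{1/2})=w\,\big(1+O(\epsilon^{1/4})\big).$$
Now $w\in\kappa^{-i}I$ for some $i_0\le i\le N$, so the right side is in $\kappa^{-i}Q$. Also $|y_n|\le\delta$ if $i_0$ was chosen large enough. This contradicts Corollary 3.3, and the claim follows from Lemma 3.1.

As $N\to\infty$, the endpoints of the path (3.5) converge to $\phi^{-1}(\pm\sqrt{w_0})$. By the definition of $\psi$, and since $i_0$ is large, $c_0+w\notin J$ for all $w\ne0$ on $\gamma$ between $0$ and $w_0$. The corresponding points $\phi^{-1}(\pm\sqrt w)$ therefore form two arcs in $E$ which end at $t^*$. The symmetry $\phi\mapsto-\phi$ exchanges these arcs, and it exchanges the two sides of the arm. So the limiting endpoints lie in $E$, in the two sectors adjacent to the arm.

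Combining finitely many such crossings with paths in $E$, we can move $t_+$ between any two given points of $E$ while $t_-$ stays fixed on a lifted ray. The same holds with the signs exchanged. If $t$ and $t'$ are nonzero points of lifted rays, we may therefore join
$$\lambda_N(t,t)\ \text{ to }\ \lambda_N(t',t)\ \text{ to }\ \lambda_N(t',t')$$
through regular parameters within $O(\epsilon)$ of $\lambda_0$.

Finally, if $c$ is close to $c_0$ on a parameter ray landing at $c_0$, then $c$ lies on the dynamical ray of the same angle, which lands at $z_1(c,0)$. As in [T], it follows that the parameter ray contains points $(c,0)=\lambda_N(t_N,t_N)$ for which $t_N$ converges to a nonzero point of a lifted ray. Apply the preceding paragraph to the two limits. $\square$

## §4. Loops around Primitive Components

In this section we use Theorem 3.5 to encircle a single small copy of $M$. We begin by recalling what we need about quadratic polynomials.

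The $j$th kneading symbol of an angle $\theta$ is $1$ if $2^{j-1}\theta\in(\theta/2,(\theta+1)/2)$, and is $0$ if $2^{j-1}\theta$ lies in the opposite open half circle. Let $\theta$ have period $m\ge2$ under doubling. Its first $m-1$ symbols form its *kneading word* $u$, and $u_1=1$. The parameter ray of angle $\theta$ lands at the root $c_\theta$ of a hyperbolic component of period $m$.

**(M1)** Periodic points of period at most $m$ can be continued along any path which avoids the roots of period at most $m$. Suppose that $c_\theta$ is primitive. Then $\overline{u0}$ and $\overline{u1}$ have exact period $m$. The loop which descends the ray, turns around $c_\theta$ and returns exchanges $\sigma^i\overline{u0}$ with $\sigma^i\overline{u1}$ for each $i$. It fixes all other points of period at most $m$. (See [S], [BT].)

**(M2)** If $c_\theta$ is on the main cardioid, then $u=1^{m-1}$. If it is any other satellite root, it lies in a tuned copy of $M$ of some period $m'$ with $1<m'<m$. Whenever $c_\theta$ lies in such a copy, $m'$ divides $m$, and $u_j=u_{j+m'}$ for all $j<m-m'$ not divisible by $m'$. (See [M], [S].)

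We call $u$ *good* if it contains $00$ and has no such divisor $m'$. By (M2), $c_\theta$ is then primitive, and the tuned copy $M_\theta$ with root $c_\theta$ is maximal.

**(M3)** For a maximal primitive copy $M_\theta$, the closed Yoccoz parapuzzle pieces containing $c_\theta$ decrease to $M_\theta$. The boundary of a deep piece is a Jordan curve made of arcs of rays and equipotentials. It meets $M$ at finitely many vertices, at which the critical point is eventually mapped to $\alpha$. As the depth increases, the angles of the boundary rays approach the compact set of tuned angles of $M_\theta$. The kneading sequences of all tuned angles begin with $u$. (See [H], [M].)

Let $\mathcal P_m\subset\Sigma$ be the set of points of exact period $m$. Let $\Gamma(m)$ be the group of permutations of $\mathcal P_m$ induced by those elements of $\Gamma$ which fix all points of smaller period. If $x,x'\in\mathcal P_m$ lie in different orbits, let $\tau(x,x')$ exchange $\sigma^ix$ with $\sigma^ix'$ for every $i$ and fix the rest of $\mathcal P_m$.

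**Proposition 4.1.** *If $u$ is a good kneading word of length $m-1$, then $\tau(\overline{u0},\overline{u1})\in\Gamma(m)$.*

**Proof.** By (M3) there is a parapuzzle piece in which $c_\theta$ is the only root of period at most $m$, and whose boundary rays have kneading sequences beginning with $u$.

We show that each vertex $c_0$ is passable. Let $\theta'$ be the angle of a boundary ray landing at $c_0$. The dynamical rays of angles $\theta'/2$ and $(\theta'+1)/2$ land at $0$ and divide the plane into two sides. The map $p$ is injective on each side, and $z_j$ lies on side $u_j$ for $1\le j<m$. If $u_{j+1}=0$, then $p$ maps the arc $[0,z_j]\subset T$ onto $[z_1,z_{j+1}]$, which passes through $0$. So $T$ contains a preimage of $0$ on side $u_j$. Since $u$ contains both $10$ and $00$, both preimages are in $T$.

Now travel through $\mathbf C-(M\cup\mathbf R_+)$ to the ray $\theta$, descend it to the boundary of the piece, go once around the boundary, and return. Near each vertex, replace a short arc by a path from Theorem 3.5. The result is a loop of regular parameters.

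All periodic points are repelling at a vertex. So those of period at most $m$ continue holomorphically over a ball about it in $\mathbf C^2$, and replacements made within such balls do not affect their monodromy. The Proposition follows from (M1). $\square$

We will need two families of good words.

**Lemma 4.2.** *The following are good kneading words.*

1. *Any word $u$ containing $00$ such that $u0$ is lexicographically greater than each of its nontrivial rotations.*
2. *The word $u=100(10)^{i-2}1$, where $m=2i+1\ge5$.*

**Proof.** (1) Let $\theta$ have binary expansion $\overline{u0}$. Then $2^j\theta \bmod 1<\theta$ for $0<j<m$. So $2^{j-1}\theta$ lies in $(0,\theta/2)$ or in $(1/2,(\theta+1)/2)$, according to its first digit. Thus the kneading word is $u$.

Suppose that there is a divisor $m'$ as in (M2). Then $u0=vb_1vb_2\cdots v0$, where $v$ has length $m'-1$ and the $b_j$ are letters. Since $u$ contains $00$, the word $v$ contains a $0$. If some $b_j=1$, the rotation beginning there has more initial ones than $u0$. If all $b_j=0$, then $u0$ equals a nontrivial rotation of itself. Both are impossible.

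(2) Choose the letter $b$ so that $ub$ has an even number of ones. Let $\theta$ have first binary digit $0$, and let the sums of its consecutive digits modulo $2$ be $\overline{ub}$. Then $2^{j-1}\theta\in(1/4,3/4)$ exactly when the $j$th letter of $\overline{ub}$ is $1$.

The word $100$ occurs once in each period of $\overline{ub}$, at the beginning. So $\theta$ has period $m$ and is the only point of its orbit in $(7/16,9/16)$. The arcs $(\theta/2,1/4)$ and $((\theta+1)/2,3/4)$ double into $(\theta,1/2)$, and hence contain no point of the orbit. Thus the kneading word is $u$.

A divisor $m'$ with $1<m'<m$ is odd and satisfies $3m'\le m$. Since $u_1=1$ and $u_{1+2m'}=0$, the word is good. $\square$

## §5. The Action on Periodic Points

We now determine the groups $\Gamma(m)$ and prove the main theorem. Join $x,x'\in\mathcal P_m$ by an edge if $\tau(x,x')\in\Gamma(m)$. By §1, this graph is invariant under the shift, complementation and reversal. The use of maximal rotations below is borrowed from the proofs of irreducibility of dynatomic curves in [S] and [BT]. Those proofs may use every root, whereas we are restricted to the good ones.

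**Lemma 5.1.** *For $m\ge4$ the graph on $\mathcal P_m$ is connected.*

**Proof.** We first connect the orbits, which we regard as cyclic words. The maximal rotation of such a word begins with a longest run of ones and ends with $0$. Lemma 4.2(1) and its complement give two moves along edges.

**A.** Change the $0$ preceding the maximal rotation to $1$. This is allowed if some occurrence of $00$ does not involve that letter.

**B.** Change the $1$ preceding the minimal rotation to $0$. This is allowed if some occurrence of $11$ does not involve that letter.

Suppose that A is allowed, and apply it as often as possible. Each move increases the number of ones, and leaves a word containing both $00$ and $11$. So we stop at a word with exactly one occurrence of $00$, followed immediately by $11$. The longest run of zeros is now unique, and B extends it to the left. This remains allowed until only those two ones are left. We arrive at $110^{m-2}$.

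By symmetry, a word on which B is allowed is connected to $001^{m-2}$. The second half of the preceding argument connects this word to $110^{m-2}$.

Suppose that neither move is allowed. Then $00$ and $11$ each occur at most once, and at least one occurs since $m>2$. If both occur, each is followed immediately by the other, and the word is $1100$, which is our target for $m=4$. If only one occurs, then $m=2i+1$, and up to complementation the word is $100(10)^{i-1}$. Lemma 4.2(2) joins it to a cyclic word containing $111$, on which B is allowed. Thus all orbits are connected.

It remains to connect some point to its shift. Move A joins $\overline{10^{m-1}}$ to the point obtained by changing the letter before each $1$. By reversal, it is also joined to the point obtained by changing the letter after each $1$. These two points differ by $\sigma$. $\square$

Let $x_1,\dots,x_r$ represent the orbits in $\mathcal P_m$. A permutation commuting with $\sigma$ has the form $x_i\mapsto\sigma^{n_i}x_{\pi(i)}$. Its *gyration number*, introduced in [BK], is $\sum n_i\in\mathbf Z/m$.

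**Proposition 5.2.** *For every $m$, the group $\Gamma(m)$ contains all permutations of $\mathcal P_m$ which commute with $\sigma$ and have gyration number zero.*

**Proof.** For $m=1$ we use complementation. For $m=2$ there is a single orbit, and there is nothing to prove.

For $m=3$ we use the result of Arai [A] that there is a loop in $\mathcal H$ whose monodromy interchanges the words $0010$ and $0110$ wherever they occur. This automorphism fixes the points of periods $1$ and $2$, and it changes the letter before each $1$ in $\overline{100}$. By the last paragraph of the proof of Lemma 5.1, the graph is connected for $m=3$ as well.

Now let $m\ge3$. Choose a spanning tree of the graph of orbits, and choose the representatives $x_i$ so that its edges have the form $\tau(x_i,x_j)$. These generate all permutations of $x_1,\dots,x_r$. Any other edge has the form $\tau(x_i,\sigma^bx_j)$. Its product with $\tau(x_i,x_j)$ rotates one orbit by $b$ and another by $-b$. Since the graph on points is connected, the numbers $b$ generate $\mathbf Z/m$. So we obtain all rotations $(n_1,\dots,n_r)$ with sum zero. $\square$

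**Theorem 5.3.** *Let $h\in\mathrm{Aut}(\sigma)$ be inert. For every $n$ there is $g\in\Gamma$ which agrees with $h$ at all periodic points of period at most $n$.*

**Proof.** Inert automorphisms satisfy the sign-gyration compatibility condition [KRW]. This says that the gyration number on $\mathcal P_m$ is $m/2$ if the permutations induced on the orbits of periods $m/2^i$, $i\ge1$, have total parity odd, and is $0$ otherwise. In particular, it is $0$ if all points of smaller period are fixed.

We argue by induction on the period. Suppose that $g\in\Gamma$ agrees with $h$ on periods less than $m$. By Lemma 1.2, $g^{-1}h$ is inert, so its gyration number on $\mathcal P_m$ is zero. By Proposition 5.2 there is $g'\in\Gamma$ which fixes the points of smaller period and agrees with $g^{-1}h$ on $\mathcal P_m$. Then $gg'$ agrees with $h$ on periods at most $m$. $\square$

**Corollary 5.4.** *For each $m\le n$, choose an arbitrary permutation of the orbits of period $m$. There is a loop in $\mathcal H$ which induces all of them. The groups $\Gamma$ and $\pi_1(\mathcal H)$ are not finitely generated.*

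**Proof.** By Proposition 5.2, $\Gamma(m)$ induces every permutation of the orbits of period $m$. The first statement follows by induction on $m$. The signs of the permutations for $4\le m\le n$ then give a surjection of $\Gamma$ onto $(\mathbf Z/2)^{n-3}$, for every $n\ge4$. $\square$

**Remark.** Arai's loop is not needed for the second statement of the Corollary, nor for Theorem 5.3 when $h$ fixes the points of period at most three.
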